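\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Pipelining Tardos's Framework for Linear Programming:\\
Exact Solutions from a Linear Number of Approximate Solves}
\author{Claude}
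\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tardos (Oper.\ Res.\ '86) showed that a linear program $\min\pr{c}{x}$, $Ax=b$, $x\ge0$ can be solved with a number of operations that is independent of $b$ and $c$. For $A\in\R^{m\times n}$, Dadush, Natura, and V\'egh (FOCS '20) reduced this task to $O(nm)$ approximate LP solves, with accuracy inverse polynomial in $n$ and the condition number $\bar\chi_A$. Their running time is $O(mn^{\omega+1}\log^2(n)\log(\bar\chi_A+n))$.

We show that $O(n)$ approximate solves suffice. This gives a deterministic algorithm that finds exact primal and dual optimal solutions, or a Farkas certificate, in $O(n^{\omega+1}\log^2(n)\log(\bar\chi^*_A+n))$ operations, where $\bar\chi^*_A\le\bar\chi_A$ is the best condition number over column rescalings. We also prove that a linear number of rounds is necessary for algorithms that see $b$ and $c$ only through rounded basic solutions, one basis per round. This holds for all $1\le m<n$ in the deterministic case, and for $n=2m$ in the randomized case.

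The algorithm tracks the optimal partitions of a two-parameter family of programs, obtained by discarding the small entries of an unknown optimal pair. These partitions are monotone in both parameters. As a result, the subproblems at different scales barely overlap, and a single approximate solve advances all of them.
\end{abstract}

\section{Introduction}

We study exact algorithms for the primal-dual pair of linear programs
\begin{equation}\label{LP}\tag{LP}
\begin{aligned}
\min\;&\pr{c}{x}\\ Ax&=b\\ x&\ge0\,,
\end{aligned}
\qquad\qquad
\begin{aligned}
\max\;&\pr{b}{y}\\ A^\top y+s&=c\\ s&\ge0\,,
\end{aligned}
\end{equation}
where $A\in\R^{m\times n}$ has rank $m$, $b\in\R^m$, $c\in\R^n$, and $n\ge2$. Running times count arithmetic operations and comparisons on real numbers. The fastest LP solvers are approximate, and the accuracy needed to round their output to an exact solution depends on $b$ and $c$. Our subject is the cost of removing this dependence.

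\paragraph{Tardos's framework}
For integer matrices, Tardos~\cite{Tar86} gave an algorithm whose operation count is polynomial in $n$ and the logarithm of the largest subdeterminant of $A$. It consists of two nested loops, one rounding $b$ and the other rounding $c$. Each loop uses a proximity theorem to settle one variable at a time, and $O(nm)$ rounded programs are solved in total.

\paragraph{Following the central path}
Vavasis and Ye~\cite{VY96} extended this result to real matrices, replacing subdeterminants by the condition number $\bar\chi_A$. They showed that the central path has $O(n^2)$ short curved pieces, which they charged to \emph{crossover events}. Their layered least squares method traverses the path in $O(n^{3.5}\log(\bar\chi_A+n))$ iterations. Dadush, Huiberts, Natura, and V\'egh~\cite{DHNV24} improved this to $O(n^{2.5}\log(n)\log(\bar\chi^*_A+n))$, where $\bar\chi_A^*$ is the infimum of $\bar\chi_{AD}$ over positive diagonal matrices $D$. They work with the circuit imbalance measures $\kappa_A$ and $\kappa^*_A$, which are within a factor $n$ of $\bar\chi_A$ and $\bar\chi_A^*$, respectively.

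More recent methods are analyzed in terms of the least number of line segments needed to follow the path~\cite{ADLNV25}. Dadush, Ma, Natura, and V\'egh~\cite{DMNV26} spend essentially matrix multiplication time per segment. The quadratic count of crossover events is tight: Mizuno, Megiddo, and Tsuchiya~\cite{MMT96} gave an instance with more than $n^2/8$ of them.

\paragraph{Exact solutions from approximate solvers}
Consider a feasible program $\min\{\pr{w}{z}: Gz=v,\ 0\le z\le u\}$ with optimum value $\OPT$. An \emph{approximate solve} with accuracy $\eps$ returns a vector $z$ such that
\begin{equation}\label{APX}\tag{APX-LP}
0\le z\le u\,,\qquad \|Gz-v\|_\infty\le\eps\,,\qquad \pr{w}{z}\le\OPT+\eps\,.
\end{equation}
The work closest to ours is by Dadush, Natura, and V\'egh~\cite{DNV20}, who rebuilt Tardos's framework on approximate solves with $\eps=1/(n\bar\chi_A)^{O(1)}$. They use $O(m)$ solves for feasibility and $O(nm)$ for optimization. With the solver of van den Brand~\cite{vdB20}, optimization takes $O(mn^{\omega+1}\log^2(n)\log(\bar\chi_A+n))$ operations.\footnote{Throughout, $\omega$ is a constant for which both $O(n^\omega)$ matrix multiplication and the bound of~\cite{vdB20} hold, for example $\omega=2.38$. Any $\omega>\max\{\omega_0,\,5/2-\alpha_0/2,\,13/6\}$ will do, where $\omega_0$ and $\alpha_0$ are the exponent and the dual exponent of matrix multiplication.} For $n=2m$, we know of no later bound with logarithmic dependence on $\bar\chi_A$ that improves the exponent $\omega+2$.

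\paragraph{Strongly polynomial algorithms}
A strongly polynomial algorithm for general LP has recently been announced by OpenAI~\cite{OAI26}. Li, Tang, and Fang~\cite{LTF26} report an improved operation count, which is $O(n^{50})$ in our notation. These bounds involve no condition number, but they exceed ours unless $\log\bar\chi^*_A>n^{46}$.

\subsection{Our Contributions}

Our main result saves a factor $m$ in the number of approximate solves for optimization.

\begin{theorem}[Pipelined Tardos Framework]\label{thm:main}
Suppose we are given an instance of \eqref{LP} and a number $M\ge\kappa^*_A$. In the following, all approximate solves have accuracy $1/(nM)^{O(1)}$, and their data are bounded by $(nM)^{O(1)}$.
\begin{enumerate}[(i)]
\item If the primal and the dual are feasible, we can find optimal solutions to both using at most $12n+3$ approximate solves, each with $O(n)$ variables and $O(m)$ equations, and $O(n^2m^{\omega-1}+n^2\log n)$ further operations.
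\item Otherwise, we can find a Farkas certificate of primal or dual infeasibility using $O(n)$ approximate solves, each with $O(n)$ variables and equations, and $O(n^{\omega+1})$ further operations.
\end{enumerate}
\end{theorem}

The resulting running times do not require an estimate $M$ in the input.

\begin{corollary}\label{cor:time}
There is a deterministic algorithm that returns optimal solutions to \eqref{LP}, or a Farkas certificate, in
\[
O\big(n^{\omega+1}\log^2(n)\log(\bar\chi^*_A+n)\big)
\]
operations. If optimal solutions exist, they can also be found, with high probability, in
\[
\tilde O\big((n^2m+nm^{2.5})\log(\bar\chi^*_A+n)+n^2m^{\omega-1}\big)
\]
operations. Here $\tilde O$ hides factors polynomial in $\log n$ and $\log\log(\bar\chi_A^*+n)$.
\end{corollary}

In~\cite{DNV20}, passing from $\bar\chi_A$ to $\bar\chi_A^*$ requires the $O(n^2m^2+n^3)$ preprocessing of~\cite{DHNV24}. This could dominate our running time, so we show that a rescaling with the same guarantee on $\kappa$ costs only one Gaussian elimination (Lemma~\ref{lem:rescale}).

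It is natural to ask whether still fewer solves could suffice. Say that an algorithm has \emph{$(q,\eps)$-access} if it knows $A$, but learns about $b$ and $c$ only in rounds of the following kind. It names $q$ bases, and it receives their primal and dual basic solutions, with a relative error of at most $\eps$ in each entry. Computation between rounds is free. The core of our method finds the optimal partition of the variables in at most $6n+1$ rounds of $(1,1/(nM)^{O(1)})$-access (Theorem~\ref{thm:partition} and Remark~\ref{rem:access}). This is optimal up to a constant factor.

\begin{theorem}[Lower Bounds]\label{thm:lower}
Let $1\le m<n$. Consider algorithms that find the optimal partition of \eqref{LP} whenever the primal and the dual are feasible. The following hold for every $\eps\in(0,1]$, even if $\eps$ depends on $A$.
\begin{enumerate}[(i)]
\item For some totally unimodular $A\in\R^{m\times n}$, every deterministic algorithm with $(1,\eps)$-access needs at least $n/2$ rounds.
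\item Let $n\ge2m\ge6$. For some $A\in\R^{m\times n}$, every randomized algorithm with $(q,\eps)$-access and success probability $2/3$ needs $\Omega(m/\log(2q))$ rounds, even if $c=0$.
\end{enumerate}
\end{theorem}

\paragraph{Overview of the approach}
Fix an optimal pair $(x^*,s^*)$, unknown to the algorithm. Erase the entries of $x^*$ up to a threshold $\xi$, and the entries of $s^*$ up to a threshold $\sigma$. What remains is an optimal pair of another program with the same matrix. Let $\cB(\xi,\sigma)$ be the largest support of a primal optimal solution of that program. Our goal is to find $\cB(0,0)$.

Suppose first that the entries of $x^*$ and $s^*$ fall into widely separated scales. The relevant thresholds then form a grid, whose two side lengths add up to $O(n)$. The nested loops of~\cite{Tar86,DNV20} can be pictured as visiting such a grid one cell at a time. We use the fact that $\cB(\xi,\sigma)$ grows as $\xi$ decreases and shrinks as $\sigma$ decreases. The set of a cell is therefore sandwiched between the sets of two earlier cells, and only the variables on which these disagree are undecided. Along an antidiagonal of the grid, the undecided sets are disjoint. A whole antidiagonal can thus be processed by one approximate solve, on a direct sum of minors of $A$, and there are only $O(n)$ antidiagonals.

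In general, the scales are neither separated nor known. To handle the first problem, we only ask for the sets $\cB(\xi,\sigma)$ up to a factor $\Lambda=O(n\kappa_A)$ in the thresholds. Our proximity result (Theorem~\ref{thm:prox}) restores the same tolerance at every step, so that errors do not accumulate. To handle the second, we read the next thresholds off a single basic solution, which lets us skip ranges that contain no entry of $x^*$ or $s^*$.

\paragraph{Comparison to layered least squares methods}
As in~\cite{VY96}, we arrange the variables in layers, work with the corresponding minors, and charge progress to the entries of an optimal solution. The difference is that the central path ties all layers to one value of the products $x_is_i$, so a layer may stay idle while another one makes progress. Our layers have independent primal and dual scales. If the approximate solves are done by a short-step interior point method~\cite{Ren88}, our algorithm takes $O(n^{1.5}\log(\bar\chi_A^*+n))$ Newton steps in total. This is a factor $n\log n$ below the iteration bound of~\cite{DHNV24}.

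\paragraph{What remains open}
Theorem~\ref{thm:lower} concerns the access model, and is not a lower bound on running time. For $m\ll n$, it leaves open whether a randomized algorithm with comparable overhead could optimize with $\tilde O(m)$ solves. We do not improve the bound of $O(m)$ solves in~\cite{DNV20} for primal feasibility. Unlike~\cite{DNV20}, we also do not output a certificate when an estimate of $\kappa_A$ is too small.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and facts on condition numbers. Section~\ref{sec:prox} introduces the sets $\cB(\xi,\sigma)$ and proves the proximity theorem. Section~\ref{sec:blackbox} states what we need from approximate solvers. Section~\ref{sec:partition} finds the optimal partition, and Section~\ref{sec:opt} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:time}. The lower bounds are in Section~\ref{sec:lower}. The proofs for the oracle and the rescaling are deferred to Section~\ref{sec:impl}.

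\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, $\1$ for the all-ones vector, and $t^+=\max\{t,0\}$. The submatrix of $T$ with rows $I$ and columns $J$ is $T_{I,J}$.

\paragraph{Linear programming in subspace formulation}
Following~\cite{DNV20}, let $W=\ker(A)$ and pick $d$ with $Ad=b$. The optimal pairs of \eqref{LP} are the solutions of
\[
\LP(W,d,c):\qquad x\in W+d\,,\quad s\in W^\perp+c\,,\quad x,s\ge0\,,\quad \pr{x}{s}=0\,.
\]
This system is \emph{feasible} if and only if both the primal and the dual are. In that case, the Goldman--Tucker theorem~\cite{GT56} gives a solution whose supports $\cB=\supp(x)$ and $\cN=\supp(s)$ partition $[n]$. By complementary slackness, every solution has $\supp(x)\subseteq\cB$ and $\supp(s)\subseteq\cN$. We call $(\cB,\cN)$ the \emph{optimal partition}.

\paragraph{Minors}
For a partition $[n]=C\cup U\cup Z$, the \emph{minor} of $W$ that leaves $C$ free and sets $Z$ to zero is the subspace $V\subseteq\R^U$ given by
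\begin{equation}\label{eq:minor}
V=\{g_U: g\in W,\ g_Z=0\}\,,\qquad\text{so that}\qquad V^\perp=\{h_U:h\in W^\perp,\ h_C=0\}\,.
\end{equation}

\paragraph{Bases}
A \emph{basis} is a set $B$ of $m$ columns such that $A_B$ is nonsingular. Its \emph{tableau} is $T=A_B^{-1}A$, with rows indexed by $B$. Its \emph{basic solutions} are the unique $\bar x\in W+d$ supported on $B$ and the unique $\bar s\in W^\perp+c$ vanishing on $B$. They need not be nonnegative, and they satisfy
\begin{equation}\label{eq:basic}
\bar x_B=Tx\quad\text{for all }x\in W+d\,,\qquad \bar s=s-T^\top s_B\quad\text{for all }s\in W^\perp+c\,.
\end{equation}
For any order of the columns, the lexicographically first basis and its tableau can be computed in $O(nm^{\omega-1})$ operations~\cite{JPS13}.

\paragraph{Sign-consistent circuit decompositions}
A nonzero vector of $W$ is \emph{elementary} if its support is inclusion-wise minimal. Every $z\in W$ is a sum of at most $n$ elementary vectors $g$ such that $g_iz_i>0$ whenever $g_i\ne0$; see \cite[Section 2]{DNV20}. Each term then satisfies $|g_i|\le|z_i|$ for all $i$.

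\subsection{The condition numbers \texorpdfstring{$\bar\chi$ and $\kappa$}{chi-bar and kappa}}

We have $\bar\chi_A=\sup_D\|A^\top(ADA^\top)^{-1}AD\|$, where $D$ ranges over the positive diagonal matrices. The \emph{circuit imbalance measure} $\kappa_A=\kappa_W$ is the largest ratio $|g_i/g_j|$ over elementary vectors $g\in W$ and $i,j\in\supp(g)$; it is $1$ if $W=\{0\}$. The following facts can be found in \cite[Section 2.1]{DNV20}; see also~\cite{DHNV24}.

\begin{proposition}\label{prop:kappa}
Let $W=\ker(A)$.
\begin{enumerate}[(i)]
\item $\kappa_A\le\bar\chi_A\le n\kappa_A$.
\item $\kappa_{W^\perp}=\kappa_W$, and $\kappa_V\le\kappa_W$ for every minor $V$ of $W$.
\item $\kappa_A$ is the largest absolute value of an entry in any tableau of $A$.
\end{enumerate}
\end{proposition}

By definition, the circuit imbalance of a direct sum is the maximum over its summands. Every nonzero entry of a tableau has absolute value at least $1/\kappa_A$, because each nonbasic column gives an elementary vector with an entry $1$.

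\paragraph{Optimal rescalings}
Let $\kappa^*_A=\inf_D\kappa_{AD}$; thus $\kappa_A^*\le\bar\chi_A^*$. The next lemma is proved in Section~\ref{sec:rescale}.

\begin{lemma}\label{lem:rescale}
In $O(nm^{\omega-1})$ operations, we can find a positive diagonal matrix $D$ with $\kappa_{AD}\le(\kappa_A^*)^3$.
\end{lemma}

\paragraph{The estimate $M$}
In Sections~\ref{sec:prox}--\ref{sec:partition}, we assume that a number $M\ge\kappa_W$ is given, and we set
\[
\Lambda=20nM\,.
\]

\section{Proximity via truncated programs}\label{sec:prox}

Assume that $\LP(W,d,c)$ is feasible, and fix a solution $(x^*,s^*)$. It is used only in the analysis. For $\xi,\sigma\ge0$, let
\[
P(\xi)=\{j:x^*_j>\xi\}\,,\qquad Q(\sigma)=\{j:s^*_j>\sigma\}\,.
\]
Let $x^\xi$ agree with $x^*$ on $P(\xi)$, let $s^\sigma$ agree with $s^*$ on $Q(\sigma)$, and let both vanish elsewhere. The \emph{truncated program} $\LP(W,x^\xi,s^\sigma)$ is feasible, as $(x^\xi,s^\sigma)$ solves it. We denote its optimal partition by $(\cB(\xi,\sigma),\cN(\xi,\sigma))$. For $\xi=\sigma=0$, this is the optimal partition of $\LP(W,d,c)$. Part (i) of the next lemma is a form of Minty's painting lemma~\cite{Min66}.

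\begin{lemma}\label{lem:paint}
Let $P,Q,\cB,\cN$ be the sets for $(\xi,\sigma)$, and let $P',Q',\cB',\cN'$ be those for $(\xi',\sigma')$.
\begin{enumerate}[(i)]
\item We have $P\subseteq\cB$ and $Q\subseteq\cN$, and there are $g\in W$ and $h\in W^\perp$ with
\[
g_{\cN}=0\,,\quad g_{\cB\setminus P}>0\,,\qquad h_{\cB}=0\,,\quad h_{\cN\setminus Q}>0\,.
\]
\item If $P\subseteq P'$ and $Q\supseteq Q'$, then $\cB\subseteq\cB'$. In particular, $\cB$ is determined by $P$ and $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inclusions in (i) hold because $(x^\xi,s^\sigma)$ solves the truncated program. Take a solution $(x,s)$ with supports $\cB$ and $\cN$, and let $g=x-x^\xi$ and $h=s-s^\sigma$.

For (ii), take $g$ for $(\xi,\sigma)$ and $h'$ for $(\xi',\sigma')$. If $g_i<0$, then $i\in P\subseteq\cB'$, so $h'_i=0$. If $h'_i<0$, then $i\in Q'\subseteq\cN$, so $g_i=0$. Hence all terms of $\pr{g}{h'}=0$ are nonnegative, and they must all vanish. An index $j\in\cB\cap\cN'$ would lie in neither $P$ nor $Q'$, and would give $g_jh'_j>0$.
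\end{proof}

For finite $\xi$ and $\sigma$, we also set $\cB(\infty,\sigma)=\emptyset$ and $\cB(\xi,\infty)=[n]$, with $\cN$ denoting the complement. The pair $(\infty,\infty)$ will never occur. With these conventions, Lemma~\ref{lem:paint} gives
\begin{equation}\label{eq:mono}
\xi\ge\xi'\ \text{ and }\ \sigma\le\sigma'\quad\Longrightarrow\quad\cB(\xi,\sigma)\subseteq\cB(\xi',\sigma')\,.
\end{equation}
A \emph{cut} is a triple $(F,\xi,\sigma)$ with $F\subseteq[n]$ and $\xi,\sigma\in[0,\infty]$ such that
\begin{equation}\label{eq:cut}
\cB(\Lambda\xi,\sigma/\Lambda)\subseteq F\subseteq\cB(\xi/\Lambda,\Lambda\sigma)\,.
\end{equation}
We call $(\xi,\sigma)$ its \emph{label}. A cut with label $(0,0)$ reveals the optimal partition. By Lemma~\ref{lem:paint}(i), every cut satisfies
\begin{equation}\label{eq:cutbounds}
x^*_j\le\Lambda\xi\quad\text{for }j\notin F\,,\qquad s^*_j\le\Lambda\sigma\quad\text{for }j\in F\,.
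\end{equation}

We will obtain cuts from a coarse substitute for points of the central path. A pair $(\hat x,\hat s)$ of nonnegative vectors is \emph{balanced} if, for every index $j$,
\[
\max\{\hat x_j,\hat s_j\}\ge\tfrac12\,,\qquad\text{and}\qquad\min\{\hat x_j,\hat s_j\}\ge1/\Lambda\ \Longrightarrow\ \max\{\hat x_j,\hat s_j\}\le2\,.
\]
The next theorem is proved by a circuit decomposition, like the Hoffman bounds in~\cite{DNV20}. Note that it assumes no upper bound on $x^*_U/\xi$ or $s^*_U/\sigma$.

\begin{theorem}\label{thm:prox}
Let $[n]=C\cup U\cup Z$ be a partition, let $V$ be the minor \eqref{eq:minor}, and let $0<\xi,\sigma<\infty$. Assume that
\[
C\subseteq\cB(\xi/\Lambda,\Lambda\sigma)\qquad\text{and}\qquad Z\subseteq\cN(\Lambda\xi,\sigma/\Lambda)\,.
\]
Let $(\hat x,\hat s)$ be a balanced pair such that
\[
\hat x\in V+x^*_U/\xi+e\,,\qquad\hat s\in V^\perp+s^*_U/\sigma+f\,,\qquad\|e\|_\infty,\|f\|_\infty\le3/\Lambda\,.
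\]
Then $(F,\xi,\sigma)$ is a cut, where $F=C\cup\{j\in U:\hat x_j\ge1/2\}$.
\end{theorem}
\begin{proof}
We claim that for every $j\in U$,
\begin{equation}\label{eq:claims}
\hat x_j\ge\tfrac12\ \Longrightarrow\ j\in\cB(\xi/\Lambda,\Lambda\sigma)\,,\qquad\qquad
\hat s_j\ge\tfrac12\ \Longrightarrow\ j\in\cN(\Lambda\xi,\sigma/\Lambda)\,.
\end{equation}
Since $\hat x_j<1/2$ implies $\hat s_j\ge1/2$, this gives \eqref{eq:cut} by the assumptions on $C$ and $Z$. Exchanging the primal and the dual swaps $C$ with $Z$ and $V$ with $V^\perp$, and it swaps the two implications. As $\kappa_{V^\perp}=\kappa_V\le M$, it suffices to prove the first one.

Let $P,Q,\cB,\cN$ be the sets for $(\xi/\Lambda,\Lambda\sigma)$. Write $x=x^*_U/\xi$ and $s=s^*_U/\sigma$, so that
\[
P\cap U=\{i:x_i>1/\Lambda\}\,,\qquad Q\cap U=\{i:s_i>\Lambda\}\,.
\]
Suppose that $\hat x_j\ge1/2$ and $j\in\cN$. Then $j\notin P$, so the vector $z=\hat x-x-e\in V$ has $z_j\ge1/2-4/\Lambda\ge1/4$. A sign-consistent decomposition of $z$ contains an elementary vector $g\in V$ with $g_j\ge1/(4n)$. For every $i\in\supp(g)$, we get
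\[
|z_i|\ge|g_i|\ge\frac1{4nM}=\frac5\Lambda\,.
\]
If $g_i<0$, then $x_i=\hat x_i-e_i-z_i\ge2/\Lambda$. Hence $i\in P$, and $s_i=0$ by complementarity. If $g_i>0$, then $\hat x_i=z_i+x_i+e_i\ge2/\Lambda$, and $\hat s_i\le2$ since the pair is balanced. Using $\hat s\ge0$, we obtain
\[
\sum_{i:g_i>0}s_ig_i=\pr{s}{g}=\pr{\hat s-f}{g}\le3n\|g\|_\infty\,.
\]
If $g_i>0$, then $\|g\|_\infty\le Mg_i$, and so $s_i\le3nM<\Lambda$. We have shown that $g$ vanishes on $Q\cap U$ and is negative only on $P$.

Let $h\in W^\perp$ be as in Lemma~\ref{lem:paint}(i). It vanishes on $\cB\supseteq C$, so $h_U\in V^\perp$ and $\pr{h_U}{g}=0$. As $h$ vanishes on $P$ and is negative only on $Q$, every term of this inner product is nonnegative. But $g_j>0$ implies $j\in\cN\setminus Q$, and so $h_jg_j>0$. This is a contradiction.
\end{proof}

\section{Black-box linear programming solvers}\label{sec:blackbox}

Any algorithm for \eqref{APX} can be used in our framework. Corollary~\ref{cor:time} relies on the following two.

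\begin{theorem}[{\cite[Theorem 1.1]{vdB20}, \cite[Theorem 1.1]{BLL21}}]\label{thm:solvers}
Let $G\in\R^{K\times N}$ have rank $K$, let $u\ge\1$, and let all entries of $G,v,w,u$ have absolute value at most $L$. A solution to \eqref{APX} can be found
\begin{enumerate}[(1)]
\item deterministically in $O(N^\omega\log^2(N)\log(NL/\eps))$ operations, and
\item with high probability in $\tilde O((NK+K^{2.5})\log(L/\eps))$ operations.
\end{enumerate}
\end{theorem}

The first bound is stated in~\cite{vdB20} for the standard form, with errors relative to the size of the data and of the feasible region. To get the form above, add slack variables for $z\le u$, solve with relative accuracy $\eps/(NL)^{O(1)}$, and replace $z$ by $\min\{z,u\}$.

We use the solver only through the following oracle, which is implemented in Section~\ref{sec:oracle}.

\begin{lemma}[\textsc{Balanced-Solver}]\label{lem:oracle}
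Let $H\in\R^{K\times N}$ contain a $K\times K$ identity submatrix, with $N\le55n$ and $\kappa_H\le M$. Assume that $\LP(\ker(H),\tilde d,\tilde c)$ is feasible, and that $\|\tilde d\|_\infty,\|\tilde c\|_\infty\le\Lambda^{14}+1$. One approximate solve yields a vector $\hat x$ such that
\begin{enumerate}[(i)]
\item $\|H(\hat x-\tilde d)\|_\infty\le1/\Lambda$, and
\item $(\hat x,\hat s)$ is balanced for some $\hat s\in\ker(H)^\perp+\tilde c$.
\end{enumerate}
This solve has constraint matrix $(H\,|\,H)$, data bounded by $\Lambda^{16}$, and accuracy $\Lambda^{-19}$.
\end{lemma}

The vector $\hat s$ is needed only in the analysis and is not computed.

\section{The partition algorithm}\label{sec:partition}

In this section, we compute the optimal partition. For $z\in\R^n_+$, let $\nu(z)$ be the least number of intervals $[t,\Lambda t]$ that cover the positive entries of $z$. Complementarity gives $\nu(x^*)+\nu(s^*)\le n$.

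\begin{theorem}\label{thm:partition}
Let $M\ge\kappa_W$, and let $(x^*,s^*)$ be any solution of $\LP(W,d,c)$. Algorithm~\ref{alg:partition} returns the optimal partition after at most
\[
6\big(\nu(x^*)+\nu(s^*)\big)+1\le6n+1
\]
rounds. Each round takes one approximate solve, with at most $110n$ variables and $55m$ equations, and $O(nm^{\omega-1}+n\log n)$ further operations.
\end{theorem}

\subsection{Staircases}

For $t,t'\in[0,\infty]$, write $t\prec t'$ if $t<t'$ and $\Lambda^3t\le t'$. The algorithm maintains a \emph{staircase}, by which we mean a sequence of cuts $(F_r,\xi_r,\sigma_r)$, $r=0,\dots,p$, with
\[
F_0\subsetneq F_1\subsetneq\dots\subsetneq F_p\,,\qquad\xi_0\succ\xi_1\succ\dots\succ\xi_p=0\,,\qquad0=\sigma_0\prec\sigma_1\prec\dots\prec\sigma_p\,.
\]
Thus $p\le n$, and if $p=0$, then $F_0=\cB(0,0)$. The following subroutine turns a collection of cuts into a staircase.

\begin{lemma}[\textsc{Thin}]\label{lem:thin}
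Suppose we are given finitely many cuts, including one with $\xi=0$ and one with $\sigma=0$. We can construct a staircase that contains, for each given label $(\xi,\sigma)$, a cut whose label $(\xi',\sigma')$ satisfies $\xi'\le\Lambda^3\xi$ and $\sigma'\le\Lambda^3\sigma$.
\end{lemma}
\begin{proof}
We proceed in four steps.
\begin{enumerate}[1.]
\item Keep one cut for each coordinatewise minimal label. Sort these cuts so that $\xi$ strictly decreases and $\sigma$ strictly increases.
\item Scan from left to right, keeping the first cut. Keep a later cut if its label has $\xi\prec\xi'$, where $(\xi',\sigma')$ is the label last kept.
\item Scan the remaining cuts from right to left, keeping the last cut. Keep an earlier cut if its label has $\sigma\prec\sigma'$, where $(\xi',\sigma')$ is the label last kept.
\item Replace each maximal run of cuts with equal sets $F_k=\dots=F_l$ by $(F_k,\xi_l,\sigma_k)$.
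\end{enumerate}
When Step 2 discards a label $(\xi,\sigma)$, we have $\xi'\le\Lambda^3\xi$ and $\sigma'\le\sigma$. When Step 3 does, we have $\xi'\le\xi$ and $\sigma'\le\Lambda^3\sigma$. Steps 1 and 4 only pass to smaller labels. This gives the claimed bounds. In particular, a label with $\xi=0$ and a label with $\sigma=0$ remain.

After Step 3, consecutive labels are separated by $\prec$ in both coordinates. By \eqref{eq:mono},
\[
F_{r-1}\subseteq\cB(\xi_{r-1}/\Lambda,\Lambda\sigma_{r-1})\subseteq\cB(\Lambda\xi_r,\sigma_r/\Lambda)\subseteq F_r\,.
\]
Step 4 makes these inclusions strict and preserves the separation. The merged triples are cuts, since
\[
\cB(\Lambda\xi_l,\sigma_k/\Lambda)\subseteq\cB(\Lambda\xi_l,\sigma_l/\Lambda)\subseteq F_l=F_k\subseteq\cB(\xi_k/\Lambda,\Lambda\sigma_k)\subseteq\cB(\xi_l/\Lambda,\Lambda\sigma_k)\,.\qedhere
\]
\end{proof}

\subsection{One round}

A round of Algorithm~\ref{alg:partition} creates a new cut between any two cuts that are at most ten positions apart. Each variable belongs to at most $1+2+\dots+10=55$ of these subproblems. Their direct sum therefore has at most $55n$ columns and $55m$ rows.

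\begin{algorithm}[htb]
\caption{\textsc{Partition}}\label{alg:partition}
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{A feasible system $\LP(W,d,c)$ with $W=\ker(A)$, and $M\ge\kappa_W$.}
\Output{The optimal partition.}
Start with the staircase $(\emptyset,\infty,0),\ ([n],0,\infty)$\;
\While{the staircase $(F_r,\xi_r,\sigma_r)_{r=0}^p$ has $p>0$}{
 Order the columns so that every $F_r$ is a prefix\;
 Compute the lexicographically first basis $B$, its tableau $T$, and $\bar x,\bar s$\;
 \ForEach{pair $0\le k<l\le p$ with $l-k\le10$}{
  $U\gets F_l\setminus F_k$;\quad $H\gets T_{B\cap U,\,U}$\;
  $\xi\gets\max\{\Lambda^3\xi_l,\ \Lambda^{-14}\|\bar x_U\|_\infty\}$;\quad
  $\sigma\gets\max\{\Lambda^3\sigma_k,\ \Lambda^{-14}\|\bar s_U\|_\infty\}$\;
  $\tilde d\gets\bar x_U/\xi+\1/\Lambda$;\quad $\tilde c\gets\bar s_U/\sigma+\1/\Lambda$\qquad (with $0/0=0$)\;
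 }
 Call \textsc{Balanced-Solver} once, on the direct sum of all the triples $(H,\tilde d,\tilde c)$\;
 \ForEach{pair $(k,l)$, with its $U,\xi,\sigma$ and its block $\hat x$ of the output}{
  Create the cut $\big(F_k\cup\{j\in U:\hat x_j\ge1/2\},\ \xi,\ \sigma\big)$\;
 }
 Apply \textsc{Thin} to the old and the new cuts to get the next staircase\;
}
\Return{$(F_0,[n]\setminus F_0)$}\;
\end{algorithm}

The two initial triples are cuts by our conventions for infinite thresholds. Now fix a round that starts from a staircase, and a pair $k<l$ with the data $U,H,\xi,\sigma,\tilde d,\tilde c$ defined in the algorithm. Since $\xi_l$ and $\sigma_k$ are finite, so are $\xi$ and $\sigma$. Let $C=F_k$ and $Z=[n]\setminus F_l$, let $V$ be the minor \eqref{eq:minor}, and set
\[
X=\|x^*_{U\cup Z}\|_\infty\,,\qquad S=\|s^*_{C\cup U}\|_\infty\,.
\]

\begin{lemma}\label{lem:data}
The following hold.
\begin{enumerate}[(i)]
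\item $\ker(H)=V$.
\item $\|\bar x_U\|_\infty\le\Lambda X\le\Lambda^2\xi_k$ and $\|\bar s_U\|_\infty\le\Lambda S\le\Lambda^2\sigma_l$.
\item $\bar x_U\in V+x^*_U+e^0$ and $\bar s_U\in V^\perp+s^*_U+f^0$, where $\|e^0\|_\infty\le\xi/\Lambda$ and $\|f^0\|_\infty\le\sigma/\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the choice of $B$, the columns in $B\cap F_r$ span those in $F_r$, for every $r$. Hence
\[
T_{B\cap U,\,C}=0\qquad\text{and}\qquad T_{B\cap Z,\,C\cup U}=0\,.
\]
A vector $g$ with $g_Z=0$ therefore lies in $W$ if and only if $Hg_U=0$ and $(Tg)_{B\cap C}=0$. The latter equations can always be met by the choice of $g_{B\cap C}$. This proves (i).

Applying \eqref{eq:basic} to $x^*$ and $s^*$ gives
\[
H\bar x_U=\bar x_{B\cap U}=Hx^*_U+T_{B\cap U,\,Z}\,x^*_Z\,,\qquad
\bar s_U=s^*_U-H^\top s^*_{B\cap U}-(T_{B\cap C,\,U})^\top s^*_{B\cap C}\,.
\]
The entries of $T$ are bounded by $M$, so $\|\bar x_U\|_\infty\le nMX$ and $\|\bar s_U\|_\infty\le nMS$. Moreover, $X\le\Lambda\xi_k$ and $S\le\Lambda\sigma_l$ by \eqref{eq:cutbounds}. This proves (ii).

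For (iii), let $e^0$ equal $T_{B\cap U,\,Z}\,x^*_Z$ on $B\cap U$ and zero elsewhere, and let $f^0=-(T_{B\cap C,\,U})^\top s^*_{B\cap C}$. The memberships follow from the last display. By \eqref{eq:cutbounds} and the choice of $\xi$ and $\sigma$,
\[
\|e^0\|_\infty\le nM\Lambda\xi_l\le\frac{\xi}{20\Lambda}\,,\qquad\|f^0\|_\infty\le nM\Lambda\sigma_k\le\frac{\sigma}{20\Lambda}\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:round}
The call to \textsc{Balanced-Solver} satisfies the assumptions of Lemma~\ref{lem:oracle}, and every triple created in the round is a cut.
\end{lemma}
\begin{proof}
Fix a pair $k<l$. The separation of the labels and Lemma~\ref{lem:data}(ii) give
\begin{equation}\label{eq:between}
\xi_l\le\xi\le\xi_k\,,\qquad\sigma_k\le\sigma\le\sigma_l\,.
\end{equation}
We may assume that $\xi,\sigma>0$. Indeed, if $\xi=0$, then $\bar x_U=0$. Replace $\xi$ by a positive number $\xi'\le\xi_k$ such that $\Lambda\xi'$ is below every positive entry of $x^*$. This changes neither $\tilde d$ nor the sets in \eqref{eq:cut}, and it preserves \eqref{eq:between} and Lemma~\ref{lem:data}(iii). The case $\sigma=0$ is treated in the same way.

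By Lemma~\ref{lem:data}(iii),
\begin{equation}\label{eq:shifted}
\tilde d\in V+x^*_U/\xi+e^1\,,\qquad\tilde c\in V^\perp+s^*_U/\sigma+f\,,\qquad\text{with }\ e^1,f\in[0,2/\Lambda]^U\,.
\end{equation}
So both $V+\tilde d$ and $V^\perp+\tilde c$ contain nonnegative vectors, and $\LP(V,\tilde d,\tilde c)$ is feasible. The matrix $H$ contains an identity on the columns $B\cap U$, and $\kappa_H=\kappa_V\le M$. The bounds on $\tilde d$ and $\tilde c$ hold by the choice of $\xi$ and $\sigma$. All these properties pass to the direct sum, so the oracle applies.

Its guarantees hold in each block. As $H$ contains an identity, $\hat x$ is within $\ell_\infty$-distance $1/\Lambda$ of $V+\tilde d$. Together with \eqref{eq:shifted}, this shows that the balanced pair $(\hat x,\hat s)$ is as required in Theorem~\ref{thm:prox}. Finally, \eqref{eq:cut}, \eqref{eq:between}, and \eqref{eq:mono} give
\[
C\subseteq\cB(\xi_k/\Lambda,\Lambda\sigma_k)\subseteq\cB(\xi/\Lambda,\Lambda\sigma)\,,\qquad
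Z\subseteq\cN(\Lambda\xi_l,\sigma_l/\Lambda)\subseteq\cN(\Lambda\xi,\sigma/\Lambda)\,.
\]
By Theorem~\ref{thm:prox}, the new triple is a cut.
\end{proof}

\subsection{Bounding the number of rounds}

We measure the labels on a logarithmic scale from which the long gaps between the entries of $x^*$, and those of $s^*$, have been removed. Closing gaps between scales is also the idea of the Frank--Tardos preprocessing~\cite{FT87}; here it is done only in the analysis. In this subsection, logarithms have base $\Lambda$. Let
\[
\Omega=\bigcup_{j\in\supp(x^*)}\big[\log x^*_j-13,\ \log x^*_j+4\big]\,.
\]
For $t\in(0,\infty]$, let $\phi(t)$ be the total length of the part of $\Omega$ below $\log t$, and let $\phi(0)=-\infty$. Define $\psi$ in the same way from $s^*$. The function $\phi$ is nondecreasing, and
\begin{equation}\label{eq:phi}
\phi(\Lambda^3t)\le\phi(t)+3\,,\qquad\phi(t)<0\iff t=0\,,\qquad\phi(\infty)\le18\,\nu(x^*)\,.
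\end{equation}
The same holds for $\psi$, with $s^*$ in place of $x^*$.

A cut $(F,\xi,\sigma)$ \emph{covers} a point $(\alpha,\beta)\in\R^2$ if $\phi(\xi)\le\alpha$ and $\psi(\sigma)\le\beta$. A set of cuts has \emph{height at most $\Phi$} if each point with $\alpha+\beta\ge\Phi$ is covered by one of them.

\begin{lemma}\label{lem:progress}
If the staircase has height at most $\Phi$ before a round, then it has height at most $\Phi-3$ after the round.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:thin} and \eqref{eq:phi}, \textsc{Thin} increases the height by at most $6$. It thus suffices to show that every point with $\alpha+\beta\ge\Phi-9$ is covered by an old or a new cut.

Let $k$ be the largest index with $\psi(\sigma_k)\le\beta-3$, and let $l$ be the smallest index with $\phi(\xi_l)\le\alpha-3$. These exist because $\sigma_0=\xi_p=0$. If $k\ge l$, then cut $k$ covers $(\alpha,\beta)$. So assume $k<l$. The point $(\alpha+12,\beta-3)$ is covered by an old cut, whose index must be at most $k$. Likewise, $(\alpha-3,\beta+12)$ is covered by an old cut of index at least $l$. Hence
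\begin{equation}\label{eq:near}
\phi(\xi_k)\le\alpha+12\,,\qquad\psi(\sigma_l)\le\beta+12\,.
\end{equation}

\paragraph{The pair $(k,l)$ is processed:}
For $k<r<l$, the choice of $k$ and $l$ and \eqref{eq:near} give
\begin{equation}\label{eq:window}
\alpha-3<\phi(\xi_r)\le\alpha+12\,,\qquad\beta-3<\psi(\sigma_r)\le\beta+12\,.
\end{equation}
These cuts are not at the ends of the staircase, so their labels are positive and finite. Let $k<r<r+1<l$. Then
\[
\cB(\Lambda\xi_r,\sigma_r/\Lambda)\subseteq F_r\subsetneq F_{r+1}\subseteq\cB(\xi_{r+1}/\Lambda,\Lambda\sigma_{r+1})\,.
\]
By Lemma~\ref{lem:paint}(ii), either $P(\Lambda\xi_r)\ne P(\xi_{r+1}/\Lambda)$ or $Q(\sigma_r/\Lambda)\ne Q(\Lambda\sigma_{r+1})$. In the first case, some $\log x^*_j$ is within distance $1$ of the interval $[\log\xi_{r+1},\log\xi_r]$. This interval has length at least $3$, so it has a subinterval of length $3$ inside $[\log x^*_j-4,\log x^*_j+4]\subseteq\Omega$. Thus $\phi(\xi_{r+1})\le\phi(\xi_r)-3$. In the second case, we similarly get $\psi(\sigma_{r+1})\ge\psi(\sigma_r)+3$.

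By \eqref{eq:window}, each of the two cases occurs for at most four values of $r$. So there are at most nine indices strictly between $k$ and $l$, that is, $l-k\le10$.

\paragraph{The new cut covers $(\alpha,\beta)$:}
Let $(\xi,\sigma)$ be the label created for $(k,l)$. We bound $\phi$ at both terms in the definition of $\xi$. First,
\[
\phi(\Lambda^3\xi_l)\le\phi(\xi_l)+3\le\alpha\,.
\]
For the second term, we may assume $\bar x_U\ne0$. By Lemma~\ref{lem:data}(ii), $X$ is then a positive entry of $x^*$, and
\[
\Lambda^{-14}\|\bar x_U\|_\infty\le\Lambda^{-13}X<\Lambda^{-1}X\le\xi_k\,.
\]
The interval $[\log X-13,\log X-1]$ has length $12$ and lies in $\Omega$. By \eqref{eq:near},
\[
\phi(\Lambda^{-14}\|\bar x_U\|_\infty)\le\phi(\xi_k)-12\le\alpha\,.
\]
Hence $\phi(\xi)\le\alpha$. The same argument with $S$ and $\sigma_l$ gives $\psi(\sigma)\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
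By Lemmas~\ref{lem:thin} and~\ref{lem:round}, the algorithm maintains a staircase, so its output is correct.

The initial staircase covers every point with $\alpha\ge\phi(\infty)$ or $\beta\ge\psi(\infty)$. Its height is therefore at most $\phi(\infty)+\psi(\infty)\le18(\nu(x^*)+\nu(s^*))$. If the algorithm performs $6(\nu(x^*)+\nu(s^*))+1$ rounds, then by Lemma~\ref{lem:progress} the height is at most $-3$ afterwards, so $(-1,-1)$ is covered. By \eqref{eq:phi}, the covering cut has label $(0,0)$. This forces $p=0$, and the algorithm stops.

The size of the approximate solve follows from Lemma~\ref{lem:oracle}. Computing the tableau, the basic solutions, and the subproblems takes $O(nm^{\omega-1})$ operations. Each new set is a prefix of the column order together with a subset of an interval $U$. These sets can be stored in total space $O(n)$, with their sizes and with constant-time membership tests. The first three steps of \textsc{Thin} sort and scan $O(n)$ labels. The remaining sets are nested, so Step 4 only compares sizes. The next column order is found by a binary search for each variable. This takes $O(n\log n)$ operations in total.
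\end{proof}

\begin{remark}\label{rem:access}
Algorithm~\ref{alg:partition} uses $d$ and $c$ only through $\bar x$ and $\bar s$, and it remains correct with $(1,\Lambda^{-16})$-access. Indeed, the analysis uses only the properties of $\bar x$ and $\bar s$ in Lemma~\ref{lem:data}. Part (ii) was proved with a factor $20$ to spare. In part (iii), the rounding adds at most $2\Lambda^{-16}\cdot\Lambda^{14}\xi\le\xi/(10\Lambda)$ to the bound $\xi/(20\Lambda)$ on $\|e^0\|_\infty$, and likewise for $f^0$.
\end{remark}

\section{The optimization algorithm}\label{sec:opt}

The optimal partition describes the two optimal faces. We find a vertex of each by running \textsc{Partition} again, with the lexicographic objective $w=(\Lambda^{-1},\Lambda^{-2},\dots,\Lambda^{-n})$.

\begin{lemma}\label{lem:vertex}
Let $U\subseteq[n]$, and let $V\subseteq\R^U$ be a subspace with $\kappa_V\le M$. Let $z$ minimize $\pr{w_U}{z}$ over the nonnegative vectors in $V+d'$. Then $z$ is the only vector in $V+d'$ that vanishes outside $\supp(z)$.
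\end{lemma}
\begin{proof}
Otherwise, there is an elementary vector $g\in V$ with $\supp(g)\subseteq\supp(z)$. Both $z+tg$ and $z-tg$ are feasible for small $t>0$, so $\pr{w_U}{g}=0$. Let $j$ be the first index in $\supp(g)$. The terms after $j$ have total absolute value at most $nM\Lambda^{-j-1}|g_j|<w_j|g_j|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $D$ as in Lemma~\ref{lem:rescale}, and replace $A$, $c$, $M$ by $AD$, $Dc$, $M^3$. Solutions and certificates translate back by diagonal scaling. We may thus assume $\kappa_A\le M$.

\paragraph{Part (i)}
Run \textsc{Partition} to find the optimal partition $(\cB,\cN)$. By solving linear systems, find $d'\in W+d$ with $d'_{\cN}=0$, and $c'\in W^\perp+c$ with $c'_{\cB}=0$. Consider the minors
\[
V_1=\{g_{\cB}:g\in W,\ g_{\cN}=0\}\,,\qquad V_2=\{g_{\cN}:g\in W\}\,.
\]
Both have codimension at most $m$ and circuit imbalance at most $M$. Padded with zeros, the nonnegative vectors in $V_1+d'_{\cB}$ are the primal optimal solutions, and those in $V_2^\perp+c'_{\cN}$ are the dual optimal slacks. As $w>0$, the systems
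\[
\LP(V_1,d'_{\cB},w_{\cB})\qquad\text{and}\qquad\LP(V_2,w_{\cN},c'_{\cN})
\]
are feasible. Run \textsc{Partition} on each one that has a nonempty index set. The first run gives the support of a minimizer of $w$ over the primal optimal face. The second does the same for the dual optimal face. By Lemma~\ref{lem:vertex}, applied to $V_1$ and $V_2^\perp$, each minimizer can be recovered from its support by solving a linear system. One more linear system gives $y$.

By Theorem~\ref{thm:partition}, the number of rounds is at most
\[
(6n+1)+(6|\cB|+1)+(6|\cN|+1)=12n+3\,,
\]
and the claimed bounds follow.

\paragraph{Part (ii)}
Apply part (i) to the program
\[
\min\{\pr{\1}{x'}:Ax-Ax'=b,\ x,x'\ge0\}\,,
\]
which is feasible and bounded. Its matrix $(A\,|\,{-A})$ has circuit imbalance $\kappa_A$ by Proposition~\ref{prop:kappa}(iii). The optimum value is zero if and only if the primal of \eqref{LP} is feasible. Otherwise, the dual optimal solution has $A^\top y\le0$ and $\pr{b}{y}>0$, so $-y$ is a Farkas certificate.

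For the dual, we may assume $m<n$. Apply the same test to the system $\hat As=\hat Ac$, $s\ge0$, where $\hat A$ has full row rank and kernel $W^\perp$. Here $\kappa_{\hat A}=\kappa_A$. A certificate for this system gives a vector $x\in W$ with $x\ge0$ and $\pr{c}{x}<0$. The two tests also decide which part of the theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
We guess $M$ by repeated squaring, as in~\cite{VY96,DNV20}. For $M=n,n^2,n^4,\dots$, run the algorithm of Theorem~\ref{thm:main}. Abort the trial if a step is undefined, or if it exceeds the operation count guaranteed for $M\ge\kappa_A^*$. Check any output directly against the optimality or Farkas conditions, and stop at the first output that passes. This happens no later than the first trial with $M\ge\kappa_A^*$, for which $\log M=O(\log(\bar\chi_A^*+n))$.

With Theorem~\ref{thm:solvers}(1), a trial takes $O(n^{\omega+1}\log^2(n)\log M)$ operations. These costs form a geometric series, which gives the first bound. For the second, run only part (i) and use Theorem~\ref{thm:solvers}(2). A trial then takes $\tilde O(n(nm+m^{2.5})\log M+n^2m^{\omega-1})$ operations, and with high probability there are $O(\log\log(\bar\chi^*_A+n))$ trials.
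\end{proof}

\section{Lower bounds on the number of rounds}\label{sec:lower}

In both constructions, the rounded answers hide the smaller scales of the data behind the larger ones.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\textbf{Part (i).} Let $k=n-m+1$, and take the constraints $x_1+\dots+x_k=1$ and $x_j=1$ for $j>k$. Set $c_j=0$ for $j>k$. The optimal partition identifies the minimizers of $c_j$ over $j\in[k]$. A basis contains exactly one index $j\in[k]$, and its dual basic solution has the entries $c_i-c_j$ for $i\in[k]$ and zeros elsewhere.

Let $t=\eps/2$. If the basis in round $r$ contains an index $j\in[k]$ that has no cost yet, the adversary sets $c_j=t^r$. In every round, it answers as if all unassigned costs were zero. After at most $k-2$ rounds, at least two costs are unassigned. The adversary may set any one of them to $0$, and the others to $t^n$.

All these completions are consistent with the answers. Indeed, consider a round whose basis contains $j$. Every cost assigned later is at most $tc_j$, so the answers have relative error at most $t/(1-t)\le\eps$. The completions have different optimal partitions, and hence $k-1=n-m$ rounds are necessary.

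Exchanging the primal and the dual replaces $m$ by $n-m$ and each basis by its complement, and the new subspace again has a totally unimodular representation. This gives an instance that requires $m$ rounds. Finally, $\max\{m,n-m\}\ge n/2$.

\medskip\noindent
\textbf{Part (ii).} Let $A$ have the columns $a_j=(1,j,\dots,j^{m-1})^\top$, any $m$ of which are independent. Let $k=\lfloor(m-1)/2\rfloor$ and $t=\eps/(4\kappa_A^2)$. Choose a uniformly random sequence $j_1,\dots,j_k$ of distinct indices, and set
\[
b=\sum_{r=1}^kt^ra_{j_r}\,,\qquad c=0\,,\qquad J=\{j_1,\dots,j_k\}\,.
\]
Let $y\in\R^m$ be the coefficient vector of the polynomial $\prod_r(\theta-j_r)^2$ in $\theta$. Then $A^\top y\ge0$ vanishes exactly on $J$, and $\pr{b}{y}=0$. So every feasible solution is supported on $J$, and the optimal partition has $\cB=J$.

The adversary discloses the sequence in order. In each round, it discloses further indices until none of the $q$ named bases contains all indices disclosed in this round, or until the sequence ends. It then answers with the exact basic solutions for the disclosed part of the sum defining $b$.

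We check that these answers are admissible. This is clear if the sequence has ended. Otherwise, each named basis $B$ misses some disclosed index $j_r$, and all entries of $A_B^{-1}a_{j_r}$ are nonzero. Each entry of $A_B^{-1}b$ is thus a sum $\sum_rt^r\tau_r$ whose first nonzero coefficient, say $\tau_{r_0}$, belongs to a disclosed index. This term has absolute value at least $t^{r_0}/\kappa_A$. The absolute values of all later terms add up to at most $2\kappa_At^{r_0+1}=(\eps/2)t^{r_0}/\kappa_A$. The relative error is therefore at most $(\eps/2)/(1-\eps/2)\le\eps$.

Given the past, each new index is uniform over at least $n-k\ge3m/2$ values. It lies in a given basis with probability at most $2/3$. So a round discloses more than $i$ indices with probability at most $q(2/3)^i$, and it discloses $O(\log(2q))$ indices in expectation. If some index is undisclosed at the end, the algorithm outputs $J$ with probability at most $1/2$. To succeed with probability $2/3$, it must see all $k$ indices with probability at least $1/3$. By Markov's inequality, this takes $\Omega(k/\log(2q))$ rounds.
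\end{proof}

\section{Implementation of the oracle and the rescaling}\label{sec:impl}

\subsection{Finding a balanced pair}\label{sec:oracle}

We give a reward for the first unit of each variable. Freund, Roundy, and Todd~\cite{FRT85} used such capped rewards to find a solution of maximum support with a single LP.

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Consider the program
\begin{equation}\label{eq:reward}
\min\ \pr{\tilde c}{u+v}-\pr{\1}{u}\qquad\text{s.t.}\qquad H(u+v)=H\tilde d\,,\quad0\le u\le\1\,,\quad v\ge0\,.
\end{equation}
Its dual can be written as
\[
\max\ \pr{H\tilde d}{y}-\sum_j(1-\hat s_j)^+\qquad\text{s.t.}\qquad\hat s=\tilde c-H^\top y\ge0\,.
\]
Both are feasible, since $\LP(\ker(H),\tilde d,\tilde c)$ is. Let $\OPT$ be their common value.

Take a basis of \eqref{eq:reward} that is primal and dual feasible. It corresponds to a basis $J$ of $H$. The nonbasic variables are $0$ or $1$, so the basic variables equal $H_J^{-1}H(\tilde d-\zeta)$ for a $0/1$ vector $\zeta$. The dual solution is $y=H_J^{-\top}(\tilde c_J-\zeta')$ for a $0/1$ vector $\zeta'$. The entries of the tableau $H_J^{-1}H$ are bounded by $M$, and this tableau contains $H_J^{-1}$ as a submatrix. So the entries of this primal solution, and those of $y$, are bounded by
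\[
NM(\Lambda^{14}+2)\le\Lambda^{16}\,.
\]
In particular, $\|y\|_1\le3\Lambda^{17}$, and adding the bounds $v\le\Lambda^{16}\1$ to \eqref{eq:reward} does not change $\OPT$. We also have $\|H\tilde d\|_\infty\le\Lambda^{16}$.

Solve the bounded program with accuracy $\eps=\Lambda^{-19}$, and return $\hat x=u+v$ for the output $(u,v)$. Then (i) holds. For (ii), let $\hat s=\tilde c-H^\top y\ge0$. For scalars $x,s\ge0$, define
\[
\gamma(x,s)=xs-\min\{x,1\}+(1-s)^+=
\begin{cases}
(1-x)(1-s)&\text{if }x,s\le1\,,\\
s(x-1)&\text{if }s\le1\le x\,,\\
x(s-1)&\text{if }x\le1\le s\,,\\
xs-1&\text{if }x,s\ge1\,.
\end{cases}
\]
Since $u_j\le\min\{\hat x_j,1\}$ and $y$ is dual optimal,
\[
\eps\ \ge\ \pr{\tilde c}{\hat x}-\sum_j\min\{\hat x_j,1\}-\OPT\ =\ \pr{y}{H(\hat x-\tilde d)}+\sum_j\gamma(\hat x_j,\hat s_j)\,.
\]
As $\gamma\ge0$, it follows that $\gamma(\hat x_j,\hat s_j)\le\eps(1+3\Lambda^{17})<1/\Lambda$ for every $j$. On the other hand, $\gamma(x,s)>1/4$ if $\max\{x,s\}<1/2$, and $\gamma(x,s)>1/\Lambda$ if $\min\{x,s\}\ge1/\Lambda$ and $\max\{x,s\}>2$. Hence $(\hat x,\hat s)$ is balanced.
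\end{proof}

\subsection{Rescaling from a single tableau}\label{sec:rescale}

As in~\cite{DHNV24}, we obtain elementary vectors from shortest paths in the graph of a tableau. That paper estimates the imbalances of all pairs of variables. We observe that the paths from one root in each component are enough.

\begin{proof}[Proof of Lemma~\ref{lem:rescale}]
Compute a basis $B$ and its tableau $T$. Form the bipartite graph on $[n]$ that joins $i\in B$ to $j\notin B$ if $T_{ij}\ne0$. The space $W$ is a direct sum over the components of this graph, so every elementary vector is supported in one component. In each component, take a breadth-first search tree from a root $\rho$. The tableau $T'$ of $AD$ has entries $T'_{ij}=T_{ij}D_{jj}/D_{ii}$. Going down the trees, choose $D$ so that $|T'_{ij}|=1$ on every tree edge. Given $T$, this takes $O(nm)$ operations.

We claim that for each $j\ne\rho$ in the component of $\rho$, some elementary vector $g\in\ker(AD)$ has $|g_j|=|g_\rho|=1$. The tree path from $\rho$ to $j$ is a shortest path, so it has no chords. Let $R$ be its set of nonbasic vertices, and let $I$ be its set of interior basic vertices. Each $i\in I$ has exactly two neighbors in $R$, and both entries of $T'$ are $\pm1$. The equations $T'_{I,R}\,g_R=0$ thus link consecutive vertices of $R$, and their solutions are the multiples of a vector $g_R\in\{\pm1\}^R$. Extend it by $g_B=-T'_{B,R}\,g_R$ and by zeros elsewhere. Then $g\in\ker(AD)$.

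Any vector of $\ker(AD)$ supported within $\supp(g)$ vanishes on $I$ and on the nonbasic indices outside $R$, and is therefore a multiple of $g$. So $g$ is elementary. An endpoint of the path either lies in $R$, or is basic and has exactly one neighbor in $R$. In both cases its entry in $g$ is $\pm1$. This proves the claim.

Now let $E$ be any positive diagonal matrix, and let $\kappa=\kappa_{ADE}$. The elementary vectors of $\ker(ADE)$ are the vectors $E^{-1}g$, for elementary $g\in\ker(AD)$. The claim gives $1/\kappa\le E_{jj}/E_{\rho\rho}\le\kappa$, and so $E_{ii}/E_{jj}\le\kappa^2$ whenever $i$ and $j$ are in the same component. For every elementary $g\in\ker(AD)$ and $i,j\in\supp(g)$, we conclude that
\[
\left|\frac{g_i}{g_j}\right|=\left|\frac{(E^{-1}g)_i}{(E^{-1}g)_j}\right|\cdot\frac{E_{ii}}{E_{jj}}\le\kappa^3\,.
\]
Taking the infimum over $E$ gives $\kappa_{AD}\le(\kappa^*_A)^3$.
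\end{proof}

\end{document}
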